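\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vhi}{\varphi}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\NUE}{NUE}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Nonergodic directions in hyperelliptic components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
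In the hyperelliptic components of strata, in every genus $g\geq2$, a
translation surface whose minimal directions are all uniquely ergodic
is shown to be a lattice surface. On every other surface in these
components, the minimal nonergodic directions have packing dimension
$1/2$ in every arc. It is also shown that their Hausdorff dimension
vanishes on a residual subset of every stratum.
\end{abstract}

\section{Introduction}
Let $\cH$ denote one of the hyperelliptic components $\cH^{hyp}(2g-2)$
or $\cH^{hyp}(g-1,g-1)$ of unit area translation surfaces of genus
$g\geq2$. A centrally symmetric convex polygon with at least eight
sides, with opposite sides identified, is an example of such a surface.
Each direction $\theta\in\bbR/\pi\bbZ$ determines a straight line flow
on $X\in\cH$, which is minimal for all but countably many $\theta$.
Write $\NE(X)$ for the set of directions in which the flow is not
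ergodic with respect to area, and $\NUE(X)\supset\NE(X)$ for the set in
which it is not uniquely ergodic. We call $X$ a \textit{lattice surface}
if its stabilizer in $\SL_2(\bbR)$ is a lattice. Veech \cite{Ve} proved
that on a lattice surface every minimal direction is uniquely ergodic.
The converse is true in genus two \cite{CM} and false in general
\cite{SW}. The problem considered here is whether it holds in $\cH$ for
$g\geq3$, and how large the set of exceptional directions must be.

\begin{Thm}\label{Thm1}
Suppose $X\in\cH$ is not a lattice surface. Then for every open arc $I$
of directions, both $\NE(X)\cap I$ and $\NUE(X)\cap I$ have packing
dimension $1/2$.
\end{Thm}

Thus every $X\in\cH$ falls into one of two cases. Either $X$ is a lattice
surface and has no minimal nonergodic direction, or its minimal
nonergodic directions have packing dimension $1/2$. In particular, the
converse to the Veech dichotomy holds throughout $\cH$.

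Theorem~1 has no genericity or Diophantine hypothesis. In this
generality, packing dimension cannot be replaced by Hausdorff dimension.

\begin{Thm}\label{Thm2}
In every stratum, $\NE(X)$ has Hausdorff dimension zero for a residual
set of surfaces $X$.
\end{Thm}

In genus two, the converse to the Veech dichotomy is due to McMullen
\cite{Mc}. Cheung and Masur \cite{CM} then found uncountably many minimal
nonergodic directions on every non-lattice surface of genus two; this is
the result closest to Theorem~1. In higher genus, the two halves of the
Veech dichotomy are independent \cite{CHM1}. Masur \cite{Ma} proved that
$\NUE(X)$ always has Hausdorff dimension at most $1/2$. Equality holds
for Diophantine slit tori \cite{Ch1,Ch2}, for non-lattice surfaces in the
nonarithmetic eigenform loci of genus two \cite{WY}, for almost every
surface in $\cH$ \cite{ChM}, and, by a recent preprint, for almost every
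surface in any stratum of genus at least two \cite{Pre}. Statements about
almost every surface do not decide whether a given one has any minimal
nonergodic direction. For the family of slit tori, Theorem~2 is due to
Boshernitzan (appendix to \cite{Ch1}), and in that family the Hausdorff
dimension is always $0$ or $1/2$ \cite{CHM2}. We do not settle whether
this last dichotomy extends to $\cH$.

As in \cite{MS,Ch2,CM}, nonergodic directions are obtained from
partitions of $X$ that exchange less and less area. The difficulty is to
make the exchanged area decrease on an arbitrary surface. The
hyperelliptic involution ensures that it never has to increase
(\S\ref{S:Corners}). If it cannot be halved in a bounded number of steps,
then it belongs to a finite set depending only on $X$
(\S\ref{S:Halving}). Apisa's classification of orbit closures \cite{Ap}
is not needed.

\section{Simple cylinders and slit tori}\label{S:Corners}
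Fix $X\in\cH$. Cylinders are open and maximal, and the \textit{modulus}
of a cylinder is its height divided by its circumference. A cylinder is
\textit{simple} if each of its two boundary components is a single saddle
connection. For $v,w\in\bbR^2$ we write $v\times w=\det(v,w)$.

\subsection{The hyperelliptic involution}
The involution $\iota$ of $X$ has derivative $-1$. The quotient map $\pi$
takes $X$ onto a sphere and sends all the zeros to \textit{one} point.
By a \textit{Weierstrass point} we shall mean a fixed point of $\iota$
that is not a zero.

A saddle connection $e$ is parallel to $\iota e$. So either $e=\iota e$
and the midpoint of $e$ is a Weierstrass point, or $\pi(e)$ is a simple
loop, which divides the sphere into two open disks. The following facts
are known; see \cite{Li,Ng}.

\begin{Lem}\label{L:Basic}
Every cylinder of $X$ is invariant under $\iota$, which exchanges its top
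and bottom. Moreover, $X$ contains a simple cylinder.
\end{Lem}
\begin{proof}
A cylinder that is not invariant embeds in the sphere, and its core curve
separates the images of its two boundary components. This is impossible,
since both contain the image of the zeros.

The Delaunay decomposition of $X$ is invariant. Cut each invariant cell
along a diagonal through its center and subdivide equivariantly, to get
an invariant triangulation. Some edge is not invariant, for otherwise $X$
would be a torus made of a triangle and its image. Among the disks
bounded by $\pi(e)$, with $e$ a non-invariant edge, choose one whose
preimage has the fewest triangles. All edges interior to this preimage
are invariant. If $\Delta$ is its triangle adjacent to $e$, then
$\Delta\cup\iota\Delta$ is a cylinder bounded by $e$ and $\iota e$.
\end{proof}

We shall use one-sided best approximations in the following form.

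\begin{Lem}\label{L:Records}
Let $Z\subset X$ be a finite set containing the zeros. Let $J$ be a
segment of a horizontal saddle connection, with no point of $Z$ in its
interior, and identify $J$ with $[-\ell,0]\times\{0\}$. Suppose $J$ is not
on the bottom of a horizontal cylinder. Then there are points
$p_j=(x_j,y_j)$, with $x_j>0$ increasing, $x_{j+1}-x_j\to\infty$ and $y_j$
strictly decreasing to $0$, such that the identification extends to a
local translation
$$f:\bigcup_j R_j\to X\setminus Z,\qquad R_j=(-\ell,x_{j+1})\times(0,y_j),$$
whose continuous extension takes each $p_j$ into $Z$.
\end{Lem}
\begin{proof}
Start with a thin rectangle over $J$ that misses $Z$ above its base. Push
its right side to the right until the interior of that side meets $Z$,
and let $p_1$ be the lowest point met. Reduce the height to $y_1$ and
repeat. An infinite horizontal half-strip without zeros consists of
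closed leaves, so by hypothesis the process does not stop. The segments
$p_jp_{j+1}$ join points of $Z$, and their vertical components are nonzero
and tend to $0$. Only finitely many segments of bounded length join
points of $Z$, so $x_{j+1}-x_j\to\infty$. Finally $y_j\to0$, or there would
again be an infinite half-strip.
\end{proof}

\subsection{Corners}
\begin{Def}
A \textit{corner} is a pair $c=(C,P)$, where $C$ is a simple cylinder and
$P$ is an embedded open parallelogram disjoint from $C$, whose sides are
saddle connections, two opposite ones being the boundary components of
$C$. The \textit{cost} of $c$ is $\area(P)$, and its \textit{handle} is
$T=\overline{C\cup P}$. Two corners are \textit{adjacent} if they have the
same cylinder or the same handle.
\end{Def}

Let $v$ be the holonomy of the core of $C$ and $w$ the holonomy of the
other two sides of $P$. We say $c$ lies \textit{over} an arc $I$ if the
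directions of $v$ and $w$ belong to $I$. A \textit{chain} is a sequence of
corners in which consecutive terms are adjacent. If two adjacent corners
have costs at most $\eps$, their cylinders satisfy
\begin{equation}\label{I:Exchange}
  \area(C\triangle C')\leq2\eps.
\end{equation}

Since $X$ is not a torus, the two sides of $P$ parallel to $w$ are
distinct and $\area(T)<1$. The handle is a torus $\bbR^2/\Lambda$ slit
along a segment of holonomy $w$. Here
\begin{equation}\label{E:Lattice}
  \Lambda=\bbZ v+\bbZ(z+w),
\end{equation}
where $z$ is the holonomy of a saddle connection crossing $C$, oriented so
that $v\times z$ and $v\times w$ have the same sign.

\begin{Lem}\label{L:Handle}
Let $c$ be a corner of cost $\eps$ and $I$ an open arc containing the
direction of $w$. There is $\rho>0$ such that, for all large $R$, at least
$\rho R$ primitive vectors $v'\in\Lambda$ with $|v'|\leq R$ are core
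holonomies of corners over $I$ with handle $T$ and cost at most $\eps$.
If $\Lambda\times w\neq\eps\bbZ$, the same holds with cost at most $\eps/2$.
\end{Lem}
\begin{proof}
Suppose $v'\in\Lambda$ is primitive and $0<|v'\times w|<\area(T)$. The
closed geodesics of $\bbR^2/\Lambda$ parallel to $v'$ that miss the slit
form a simple cylinder. Those that cross the slit do so once, and they
sweep out a parallelogram. This is a corner of cost $|v'\times w|$.

The group $\Lambda\times w$ contains $\eps$. If it equals $(\eps/m)\bbZ$,
the solutions of $v'\times w=\eps/m$ are primitive and form an arithmetic
progression. Otherwise $w$ is not parallel to any nonzero vector of
$\Lambda$. In this case, for each $\eta>0$, the number of primitive $v'$
with $|v'|\leq R$ and $0<|v'\times w|\leq\eta$ is at least a positive
multiple of $R$ for all large $R$, by \cite[Corollary~4.5]{Ch2}. Take
$\eta=\eps/2$. In both cases, all but finitely many of the vectors found
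have direction in $I$.
\end{proof}

\subsection{Corners with a given cylinder}
Part (b) of the next lemma is a geometric counterpart of the palindromic
structure of symmetric interval exchanges found by Ferenczi and Zamboni
\cite{FZ}; see also \cite{DU}. We need it with no restriction on
horizontal saddle connections.

\begin{Lem}\label{L:Cylinder}
Let $C$ be a horizontal simple cylinder with top boundary $\gamma$.
\begin{enumerate}
\item[(a)] Suppose $\gamma$ is on the bottom of a horizontal cylinder $D$
with core holonomy $d$. Then there are corners $(C,P_k)$, $k\in\bbZ$, of
equal cost, with $P_k\subset D$ and $w_k=w_0+kd$. Every corner $(C,P)$ with
$P\subset D$ is one of these. Any other corner $(C,P)$ costs at least
twice as much.
\item[(b)] Otherwise, there are corners $(C,P_k)$ whose costs tend to $0$
and for which the direction of $w_k$ tends to the horizontal.
\end{enumerate}
\end{Lem}
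\begin{proof}
The bottom of $C$ is $\iota\gamma$, and $\iota\gamma\neq\gamma$ because
$g\geq2$.

(a) We have $D\neq C$, and $\iota\gamma$ is on the top of $D$ by
Lemma~\ref{L:Basic}. The $P_k$ are the parallelograms in $D$ joining
$\gamma$ to $\iota\gamma$. Any $P$ begins and ends with a full crossing of
$D$. If $P\not\subset D$ these are different crossings, so the height of
$P$ is at least twice that of $D$.

(b) Apply Lemma~\ref{L:Records} with $J=\gamma$ and with $Z$ the set of
zeros and Weierstrass points.
\textbf{Claim:} $f(p_j)$ is a Weierstrass point for infinitely many $j$.

Suppose instead that $f(p_j)$ is a zero for all $j\geq j_0$. The segment
from $0$ to $p_j$ then gives a saddle connection $e_j$. It contains no
Weierstrass point, so $\pi(e_j)$ is a simple loop. Let $\Delta_j$ be the
triangle with vertices $0,p_j,p_{j+1}$. Apart from its vertices it lies in
$R_j$, and therefore misses $Z$.

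The map $\pi\circ f$ is injective on the interior of $\Delta_j$. If not,
it would identify two overlapping parts of $\Delta_j$ by a half-turn or a
nontrivial translation. The center of such a half-turn would be a
Weierstrass point inside $\Delta_j$. When two distinct translates of a
triangle have overlapping interiors, a vertex of one is a non-vertex point
of the other. Either way a non-vertex point of $\Delta_j$ would map into
$Z$, which is impossible.

It follows that the loops $\pi(e_j)$ and $\pi(e_{j+1})$ meet only at their
base point and miss the image of the interior of $\Delta_j$. Orient $e_j$
away from $0$, and let $B_j$ be the disk to the right of $\pi(e_j)$. The
triangle is to the right of $e_j$ and to the left of $e_{j+1}$. Hence $B_j$
contains $B_{j+1}$ and the image of the interior of $e_{j+1}$. The $e_j$
with $j\geq j_0$ therefore have pairwise disjoint interiors. Any such
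family of saddle connections is finite, and the claim follows.

Now take $j$ large, with $f(p_j)$ a Weierstrass point, such that
$x_{j+1}>x_j+\ell/2$ and $2y_j$ is less than the height of $C$. Let $\Pi$
be the closed parallelogram with base $J$ and center $p_j$. Its points with
$0<y<y_j$ lie in $R_j$, and its points with $y=y_j$ to the left of $p_j$ lie
in $R_{j-1}$. The formula $f(2p_j-p)=\iota f(p)$, which holds near $p_j$,
extends $f$ from these points to all of $\Pi$. We obtain an immersed
parallelogram from $\gamma$ to $\iota\gamma$ with zeros only at its
vertices.

This parallelogram is swept out by parallel segments from $\gamma$ to
$\iota\gamma$. A segment that entered $C$ would be too short vertically to
leave it, so none does. In particular none of them crosses $\gamma$, and so
they are embedded and disjoint. We have found a corner of cost $2\ell y_j$
with $w=2p_j+(\ell,0)$.
\end{proof}

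\begin{Def}
A corner $(C,P)$ of cost $\eps$ is \textit{tight} if
$\Lambda\times w=\eps\bbZ$ and $P$ lies in a cylinder $D$ parallel to $C$.
\end{Def}

Lemmas~\ref{L:Handle} and \ref{L:Cylinder} give two facts about a corner
$c$ of cost $\eps$.
\begin{enumerate}
\item[(F1)] Over any open arc containing the direction of $C$, there is a
corner with cylinder $C$ and cost at most $\eps$.
\item[(F2)] If $c$ lies over an open arc $I$ and is not tight, then it is
adjacent to a corner over $I$ of cost at most $\eps/2$.
\end{enumerate}
If $c$ is tight, then $w$ is parallel to a vector of $\Lambda$. In that
case $T$ is the closure of a single cylinder $E$ parallel to $w$, and
\begin{equation}\label{E:Difference}
  \eps=\area(E)-\area(C).
\end{equation}

\section{Analysis of tight corners}\label{S:Halving}
The goal of this section is Proposition~\ref{P:Halving}, which says that
any small enough cost can be halved in a bounded number of steps.
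Lemma~\ref{L:Tight} identifies the only obstruction, and
Lemma~\ref{L:Finite} shows that it occurs for only finitely many costs.

\subsection{Twisting a family of cylinders}
A direction is \textit{parabolic} if it decomposes $X$ into cylinders with
commensurable moduli. Given any horizontal cylinder $G$, let $\cP(G)$ be
the union of the closures of the horizontal cylinders whose moduli are
commensurable with that of $G$. Choose $\tau>0$ whose product with each of
these moduli is an integer. There is a homeomorphism $\vhi$ of $X$ that
fixes every horizontal saddle connection pointwise, is the identity
outside $\cP(G)$, and is affine on $\cP(G)$ with derivative
$(x,y)\mapsto(x+\tau y,y)$. We call it a \textit{twist} of $\cP(G)$. The same
definitions apply in any direction.

\begin{Lem}\label{L:Beam}
Let $U\subset\cP(G)$ be open and $s\in\bbR$. Suppose that, for $k=0$ and
for all large $k$, no ray from $\vhi^k(U)$ in direction $(s+k\tau,1)$ meets
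a zero. Then every ray from $U$ in direction $(s,1)$ stays in $\cP(G)$.
\end{Lem}
\begin{proof}
Suppose some ray leaves. The first exit points of this ray and of nearby
ones fill a segment $J$ of a horizontal saddle connection, with the
complement of $\cP(G)$ just above it. Apply $\vhi^k$ to the parts of these
rays before they exit. Since $\vhi$ fixes $J$, we find that for all large
$k$ no ray from $J$ in direction $(s+k\tau,1)$ meets a zero.

Assume first that $J$ is not on the bottom of a horizontal cylinder, and
apply Lemma~\ref{L:Records} with $Z$ the set of zeros. Once
$\tau y_j<|J|$, there is an integer $k$ for which
$x_j-(s+k\tau)y_j$ is the abscissa of an interior point of $J$. The segment
from that point to $p_j$ lies in $R_j$ and ends at a zero. Since
$k\to\infty$ with $j$, this is a contradiction.

So $J$ is on the bottom of a horizontal cylinder $H$. As
$H\not\subset\cP(G)$, the product of $\tau$ and the modulus of $H$ is
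irrational. The rays from $J$ in direction $(s+k\tau,1)$ reach the top of
$H$ in an interval of length $|J|$, which moves by an irrational rotation
as $k$ increases. It contains a zero for infinitely many $k>0$, again a
contradiction.
\end{proof}

Put $N=6g$.

\begin{Lem}\label{L:Tight}
Let $c_0$ be a corner of cost $\eps$ over an open arc $I$. Let $\cC_j$ be
the set of corners joined to $c_0$ by a chain of at most $j$ steps, all of
whose terms lie over $I$ and have cost $\eps$. If every corner in $\cC_N$ is
tight, then both directions of $c_0$ are parabolic.
\end{Lem}
\begin{proof}
For $c\in\cC_N$ write $C(c)$, $P(c)$ and $D(c)$ for the objects in the
definition of tightness. Letters without an argument refer to $c_0$.

\textit{Step 1: two twists.} For large $k$ the corner $(C,P_k)$ of
Lemma~\ref{L:Cylinder}(a) is in $\cC_1$, so it is tight. By
(\ref{E:Lattice}) this gives $z\times w_k\in\eps\bbZ$. Subtracting
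consecutive terms, $z\times d\in\eps\bbZ$. If $h_C$ and $h_D$ denote the
heights, then $|z\times d|=h_C|d|$ and $\eps=h_D|v|$. Hence $C$ and $D$ have
commensurable moduli, and both
$$\cP_1=\cP(C)\qquad\text{and}\qquad\cP_2=\cP(E)$$
contain the handle $T$. Let $\vhi_i$ be a twist of $\cP_i$.

The map $\vhi_i^k$ takes corners with handle in $\cP_i$ to corners of the
same cost, and it preserves adjacency. As $k\to\infty$, it moves every
direction toward the fixed direction of the twist, which is in $I$. Also,
$\vhi_i^kc_0$ is adjacent to $c_0$, because $\vhi_1$ preserves $C$ and $\vhi_2$
preserves $T$. Consequently, if $c\in\cC_j$ is reached by a chain as in the
definition of $\cC_j$ whose handles all lie in $\cP_i$, then
\begin{equation}\label{E:Push}
  \vhi_i^kc\in\cC_{j+1}\quad\text{for all large $k$.}
\end{equation}

\textit{Step 2: $C(c)\cup D(c)\subset\cP_i$ for $c\in\cC_j$, $j<N$ and
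$i=1,2$.} We use induction on $j$. First, the handle of $c$ lies in
$\cP_i$. For $j=0$ this is Step~1. For $j>0$, let $c'\in\cC_{j-1}$ be adjacent
to $c$. Either they have the same handle, or $C(c)=C(c')$ and then
$D(c)=D(c')$. In both cases the handle of $c$ lies in the closure of
$C(c')\cup D(c')$.

If $C(c)$ is parallel to the cylinders of $\cP_i$, then $D(c)$ is one of
them, since it contains $P(c)$. Otherwise, (\ref{E:Push}) shows that
$\vhi_i^kc$ is tight for all large $k$. So every trajectory through
$\vhi_i^kP(c)$ parallel to $\vhi_i^kC(c)$ is a closed geodesic, as it is for
$k=0$. By Lemma~\ref{L:Beam}, the trajectories through $P(c)$ parallel to
$C(c)$ stay in $\cP_i$. They sweep out $D(c)$, which completes the
induction.

\textit{Step 3: $\cP_1=\cP_2=X$.} For $j<N$ let $K_j$ be the closure of the
union of the cylinders $C(c)$ and $D(c)$ with $c\in\cC_j$. Let $K_j^i$ be the
union of the closures of those cylinders of $\cP_i$ that meet $K_j$. We
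claim that
$$K_j\subset K_j^i\subset K_{j+1}\qquad\text{for } j<N-1.$$
The first inclusion follows from Step~2. For the second, let $H$ be a
cylinder of $\cP_i$ that meets $G$, where $G$ is $C(c)$ or $D(c)$ and
$c\in\cC_j$. Either $G=H$, or $G$ crosses $H$ from bottom to top. On a dense
set of closed geodesics of $H$ the map $\vhi_i$ is an irrational rotation.
So for any $k_0$, the union of the sets $\vhi_i^k(G\cap H)$ with $k\geq k_0$
is dense in $H$. For $k_0$ large this union lies in $K_{j+1}$, by
(\ref{E:Push}) and Step~2. This proves the claim.

Thus $K_0^1\subset K_1^2\subset K_2^1\subset K_3^2\subset\cdots$. There are
at most $3g-3$ cylinders in any direction, so
$K_j^1=K_{j+1}^2=K_{j+2}^1$ for some $j\leq6g-8$. The boundary of this set is
a union of saddle connections parallel to both $v$ and $w$, and is
therefore empty. Since $X$ is connected, the set is all of $X$.
\end{proof}

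\subsection{Areas of cylinders in parabolic directions}
We use the following consequence of Thurston's construction \cite{Th};
see \cite{HL}. If $X$ has two parabolic directions, then there are
$A\in\GL_2^+(\bbR)$ and a totally real number field $K$ such that every
saddle connection of $AX$ has holonomy in $K^2$. In particular, such
surfaces lie in countably many $\SL_2(\bbR)$-orbits.

\begin{Lem}\label{L:Finite}
If $X$ has two parabolic directions, then the set $\cA$ of areas of all
cylinders in all its parabolic directions is finite.
\end{Lem}
\begin{proof}
Pass to $AX$ and measure areas as fractions of the total area. The area of
a cylinder is a cross product of two relative periods, and the total area
lies in $K$. Hence $\cA$ is contained in a finitely generated additive
subgroup $\Gamma$ of $K$.

In a parabolic direction, the core holonomies are $\lambda_iv_1$ with
$\lambda_i\in K$, and the moduli are proportional to positive integers
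$n_i$. The $i$th cylinder therefore occupies the fraction
$$a_i=\frac{n_i\lambda_i^2}{\sum_jn_j\lambda_j^2}$$
of the area. Since $K$ is totally real, all Galois conjugates of $a_i$ lie
in $[0,1]$. The real embeddings of $K$ identify $\Gamma$ with a discrete
subgroup of $\bbR^{[K:\bbQ]}$, which has only finitely many points in the
unit cube.
\end{proof}

Let $\eps_0(X)>0$ be the least positive difference of two elements of
$\cA$. Put $\eps_0(X)=\infty$ if there is no such difference, or if $X$ has
at most one parabolic direction.

\begin{Prop}\label{P:Halving}
Let $c_0$ be a corner of cost $\eps<\eps_0(X)$ over an open arc $I$. Then
there is a chain $c_0,\dots,c_n$ over $I$, with $n\leq N+1$, in which $c_n$
has cost at most $\eps/2$ and all other terms have cost $\eps$.
\end{Prop}
\begin{proof}
If every corner in $\cC_N$ were tight, Lemma~\ref{L:Tight} and
(\ref{E:Difference}) would give $\eps\geq\eps_0(X)$. So some corner in
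$\cC_N$ is not tight, and we apply (F2) to it.
\end{proof}

\section{Nonergodic directions and packing dimension}
We now prove Theorem~1. Write $g_t=\mathrm{diag}(e^t,e^{-t})$, and let
$r_\theta$ be a rotation taking the direction $\theta$ to the vertical.

Two facts about orbit closures are needed. By \cite{EMM}, the closure
$\cM$ of $\SL_2(\bbR)X$ is an immersed submanifold carrying an invariant
probability measure of full support, and it has dimension greater than $3$
unless $X$ is a lattice surface. By \cite{CE}, for almost every $\theta$
the ray $(g_tr_\theta X)_{t\geq0}$ equidistributes with respect to this
measure.

\begin{Lem}\label{L:Start}
If $X\in\cH$ is not a lattice surface, there is $\kappa>0$ such that over
every open arc $I$ there are corners of arbitrarily small cost with
$\kappa<\area(C)<1-\kappa$.
\end{Lem}
\begin{proof}
Countably many orbits do not cover $\cM$, so some $Y\in\cM$ has at most one
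parabolic direction. By Lemmas~\ref{L:Basic} and \ref{L:Cylinder}, $Y$ has a
corner. Since $\eps_0(Y)=\infty$, repeated use of
Proposition~\ref{P:Halving} gives an infinite chain on $Y$ whose costs are
nonincreasing and tend to $0$. At each step either $C$ or $T$ is unchanged,
and the cost is $\area(T)-\area(C)$. So $\area(C)$ is nondecreasing and
$\area(T)$ is nonincreasing. As the first handle has area less than $1$,
there is $\kappa>0$ with $\kappa<\area(C)<1-\kappa$ along the whole chain.

Fix a corner in this chain. It persists on all surfaces near $Y$, with
nearly the same holonomies and areas. Choose $\theta\in I$ and
$t_n\to\infty$ with $g_{t_n}r_\theta X\to Y$, and pull the corner back to $X$.
The resulting vectors $v$ and $w$ have components $O(e^{-t_n})$
perpendicular to $\theta$, while their lengths are at least that of the
shortest saddle connection of $X$. Hence their directions lie in $I$ for
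large $n$.
\end{proof}

The next lemma takes the place of the Masur--Smillie criterion \cite{MS}.
It holds in any stratum. Surfaces near a given one are identified with it
by maps that are affine on the triangles of a common triangulation.

\begin{Lem}\label{L:Limit}
Let $(X_n,\theta_n)\to(X,\theta)$. Suppose $u_n$ is invariant under the flow
on $X_n$ in direction $\theta_n$, that $|u_n|\leq1$, and that $u_n\to u$ in the
weak-$*$ topology of $L^\infty$. Then $u$ is invariant under the flow on $X$
in direction $\theta$.
\end{Lem}
\begin{proof}
Denote the flows by $F^n_t$ and $F_t$, and the area measures by $m_n$ and
$m$. For $f$ continuous and $t$ fixed, $f\circ F^n_t\to f\circ F_t$ boundedly
almost everywhere, and $dm_n/dm\to1$ uniformly. So the identity
$\int u_n\,(f\circ F^n_t)\,dm_n=\int u_nf\,dm_n$ passes to the limit.
\end{proof}

Recall two properties of packing dimension \cite[Chapter~3]{Fa}. A
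countable union of sets of upper box dimension at most $s$ has packing
dimension at most $s$. If every nonempty relatively open subset of a
nonempty compact set $F$ has upper box dimension at least $s$, then $F$ has
packing dimension at least $s$.

\begin{Prop}\label{P:Lower}
If $X\in\cH$ is not a lattice surface and $I$ is an open arc, then
$\NE(X)\cap\overline I$ has packing dimension at least $1/2$.
\end{Prop}
\begin{proof}
Put $L=4(N+2)$. By Lemma~\ref{L:Start} there is a corner over $I$, with
cylinder $C_*$ of area $a$ and cost $\eps_*$, such that
$$\eps_*<\eps_0(X)\qquad\text{and}\qquad L\eps_*<\min(a,1-a).$$
Call a corner with cylinder $C$ and cost $\eps$ \textit{good} if it lies
over $I$ and
\begin{equation}\label{I:Good}
  \area(C\triangle C_*)+L\eps\leq L\eps_*.
\end{equation}
Let $F\subset\overline I$ be the closure of the set of directions of the
cylinders of good corners. It is nonempty, since the initial corner is
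good.

We first show that $F\subset\NE(X)$. The indicator function of a cylinder is
invariant in the direction of that cylinder. By Lemma~\ref{L:Limit} and
(\ref{I:Good}), each $\theta\in F$ has an invariant function $u$ with
$\|u-1_{C_*}\|_1\leq L\eps_*$. Every constant is at $L^1$ distance at least
$\min(a,1-a)$ from $1_{C_*}$, so $u$ is not constant.

Now let $J$ be an open arc that meets $F$. It contains the direction of the
cylinder $C$ of some good corner, of cost $\eps\leq\eps_*$. Shrinking $J$, we
may assume $J\subset I$. By (F1) there is a corner $c'$ over $J$ with
cylinder $C$ and cost at most $\eps$. Let $c''$ be any corner over $J$ of cost
at most $\eps$ with the same handle as $c'$.
\textbf{Claim:} the direction of the cylinder of $c''$ belongs to $F$.

Let $J'\subset J$ be any open arc about this direction. Apply (F1) to $c''$
and then Proposition~\ref{P:Halving}, both over $J'$. We reach a corner over
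$J'$ of cost at most $\eps/2$. Starting from $C$, the cylinder has changed at
most $N+2$ times. By (\ref{I:Exchange}), the first term of (\ref{I:Good}) has
grown by at most $2(N+2)\eps=L\eps/2$. The second term has dropped by at
least $L\eps/2$. So the new corner is good. As $J'$ is arbitrarily small,
the claim follows.

By Lemma~\ref{L:Handle} and the claim, for all large $R$ the set $F\cap J$
contains the directions of at least $\rho R$ primitive vectors of length at
most $R$ in a fixed lattice. These make at least $\rho R/2$ distinct
directions, and any two are separated by at least a fixed multiple of
$R^{-2}$. Hence $F\cap J$ has upper box dimension at least $1/2$. Therefore
$F$ has packing dimension at least $1/2$.
\end{proof}

For the upper bound we adapt the covering argument of \cite{AAE}. It uses
the following result of Eskin--Masur \cite{EM} and Athreya
\cite[Lemma~2.10]{At}. For each $\delta\in(0,1)$ there is a constant $B$ such
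that, for every sufficiently large $t$, there are $b>0$ and a proper
function $V:\cH\to(0,\infty)$ with $V(hY)\leq BV(Y)$ whenever $\|h\|\leq10$,
and
\begin{equation}\label{I:Drift}
  \int_{\mathrm{SO}(2)}V(g_trY)\,dr\leq Be^{-(1-\delta)t}V(Y)+b
  \qquad\text{for all } Y\in\cH.
\end{equation}

\begin{Prop}\label{P:Upper}
For every $X\in\cH$, the set $\NUE(X)$ has packing dimension at most $1/2$.
\end{Prop}
\begin{proof}
By Masur's criterion \cite{Ma}, the ray $g_tr_\theta X$ leaves every compact
set when $\theta\in\NUE(X)$. Let
$h_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. For
$s\in[0,1]$ and $t\geq0$ we can write $g_th_s=hg_tr$, where $\|h\|\leq2$ and $r$
is a rotation through the angle $\arctan s$. After rotating $X$ finitely
many times, it suffices to bound the dimension of the set of $s\in[0,1)$
for which $g_th_sX$ diverges.

Fix $\delta$, and choose $t$ large with $q=e^{2t}$ an integer. The value of
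$V(g_th_sY)$ changes by a factor of at most $B$ when $s$ changes by at most
$1/q$. So (\ref{I:Drift}) gives $B'$ independent of $t$, and a number $V_0$,
such that
$$\sum_{i=0}^{q-1}V(g_th_{i/q}Y)\leq B'q^{(1+\delta)/2}\,V(Y)
  \qquad\text{whenever } V(Y)\geq V_0.$$
Let $s_n=q^{-n}\lfloor q^ns\rfloor$, and let $S_m$ be the set of $s$ with
$V(g_{nt}h_{s_n}X)\geq V_0$ for all $n\geq m$. Every divergent parameter lies
in some $S_m$. We have
$g_th_{i/q}\,g_{nt}h_{s_n}=g_{(n+1)t}h_{s_n+iq^{-n-1}}$. By induction, the sum
of $V(g_{nt}h_{s_n}X)$ over the distinct values of $s_n$ with $s\in S_m$ is
$O((B'q^{(1+\delta)/2})^n)$. Each term is at least $V_0$, so $S_m$ has upper
box dimension at most
$$\frac{1+\delta}{2}+\frac{\log B'}{\log q}.$$
This bounds the packing dimension of the set of divergent parameters. Let
$t\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1}]
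Apply Proposition~\ref{P:Lower} to an arc whose closure lies in $I$, and
combine it with Proposition~\ref{P:Upper} and the inclusion
$\NE(X)\subset\NUE(X)$.
\end{proof}

\section{Generic surfaces and Hausdorff dimension}
Here $X$ ranges over the unit area surfaces in an arbitrary stratum.

\begin{proof}[Proof of Theorem~\ref{Thm2}]
It is enough to work in an open set $U$ of marked surfaces with a common
triangulation, all identified with one surface $S$. Let $(f_i)$ be a dense
sequence in $C(S)$. Let $K_{i,n}(X)$ be the set of directions having an
invariant function $u$ with
$$|u|\leq1,\qquad\int_Xu=0,\qquad\int_Xuf_i\geq1/n.$$
Then $\NE(X)$ is the union of the sets $K_{i,n}(X)$. By
Lemma~\ref{L:Limit}, the set of pairs $(X,\theta)$ with
$\theta\in K_{i,n}(X)$ is closed.

Let $U_{i,n,k}$ consist of those $X\in U$ for which $K_{i,n}(X)$ is covered by
finitely many open arcs $J$ with $\sum|J|^{1/k}<1/k$. This set is open, by
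the closedness just noted and the compactness of the circle of directions.
It contains every lattice surface in $U$, since for such a surface
$K_{i,n}(X)$ is compact and, by Veech's theorem, countable. Rescaled
square-tiled surfaces are lattice surfaces and are dense, so $U_{i,n,k}$ is
dense. For $X$ in the residual set $\bigcap_{i,n,k}U_{i,n,k}$, every
$K_{i,n}(X)$ has Hausdorff dimension zero, and hence so does $\NE(X)$.
\end{proof}

\end{document}
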